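# Shattering for laws of polynomial multimatrix models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a multimatrix model with a fixed polynomial potential can be in a glass phase. We construct an open set of confining polynomials $V$ for which the law with density proportional to $e^{-N\operatorname{Tr}V}$ splits, outside a set of probability $e^{-cN^2}$, into unitarily invariant clusters. Each cluster has probability at most $e^{-cN^2}$, and distinct clusters are at distance at least $c$ in the normalized Hilbert–Schmidt norm. The potential has no random coefficients and does not depend on $N$. As a consequence, the law cannot be approximated by Lipschitz transport from the GUE, nor by a mixture of $e^{cN^2}$ such transports, and the Langevin dynamics at equilibrium is trapped for a time $e^{cN^2}$. The proof uses some of the matrices as the couplings of a spin glass, and freezes them by encoding them in the position of the spin glass variable itself.

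## 1. Introduction

A multimatrix model is a random $d$-tuple of $N\times N$ Hermitian matrices with law

$$d\mu_V^N(x)=\frac1{Z_V^N}\,e^{-N^2\operatorname{tr}V(x)}\,dx .$$

Here $\operatorname{tr}=N^{-1}\operatorname{Tr}$, and $V$ is a self-adjoint polynomial in $d$ noncommuting variables that does not depend on $N$. We call $V$ *confining* if it has even degree $2k$ and $\operatorname{tr}V(x)\ge a\sum_i\operatorname{tr}x_i^{2k}-b$ for some $a,b>0$ independent of $N$. Distances are measured by $\|x\|_2=(\sum_i\operatorname{tr}x_i^*x_i)^{1/2}$. A set or function is *invariant* if it is unchanged by simultaneous unitary conjugation.

The theory of these models has been built largely on convexity. Under suitable convexity or smallness assumptions, the Langevin dynamics forgets its initial condition, moments converge, and the limit is a regular image of a free semicircular family [GMS06, GS09, GS14, DGS21, JLS22]. Jekel, Nikitopoulos and Parraud [JNP26] proved a precise form of this picture near the quadratic potential. They show that $\mu_V^N$ is the image of the GUE under a map with an expansion in $1/N^2$, whose coefficients are noncommutative smooth functions. They also point out that the non-convex case is largely open.

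For one matrix, non-convexity leads to polynomially many sectors, labelled by filling fractions, and one recovers an expansion by summing over them [BG24]. For several matrices, particular families have been treated at low temperature [GMS22]. The large deviation principle that would describe general potentials remains open [BCG03, GHR26], and its natural candidate rate function is now known to be incorrect [OA26b, Jek26].

One could still hope that every polynomial model is a mixture of a moderate number of phases, each a regular image of the GUE. Our first theorem says that this is false, even approximately. Let $d_{\rm BL}(\nu,\mu)$ be the supremum of $|\int f\,d\nu-\int f\,d\mu|$ over invariant $1$-Lipschitz functions $f$ with values in $[0,1]$.

**Theorem 1.1 (Non-existence of transport).** *There are a confining polynomial $V$ and $c>0$ with the following properties.*

1. *Let $\nu^N$ be a convex combination of at most $e^{cN^2}$ measures, each the image of a GUE tuple of any length under an $L_N$-Lipschitz map. If $L_N=o(N)$, then $\liminf_N d_{\rm BL}(\nu^N,\mu_V^N)\ge c$.*
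2. *For large $N$, any map sending a GUE tuple exactly to $\mu_V^N$ has Lipschitz constant at least $e^{cN^2}$.*

The maps may depend on $N$ in any way. A noncommutative continuous function in the sense of [JNP26] is, on operator norm balls, a uniform limit of maps with dimension-free Lipschitz constants. So for this $V$ even the leading term of their expansion cannot exist. We deduce Theorem 1.1 from the following description of the measure, which is our main result.

**Theorem 1.2 (Shattering).** *There are integers $d,k$, a constant $c>0$, and a nonempty open subset $\mathcal O$ of the self-adjoint polynomials of degree at most $2k$ in $d$ variables, all of them confining, with the following property. For every large $N$ there are finitely many compact invariant sets $\mathcal C_1,\mathcal C_2,\dots$ of Hermitian $d$-tuples such that, for every $V\in\mathcal O$,*

1. $\mu_V^N\big(\bigcup_j\mathcal C_j\big)\ge1-e^{-cN^2}$*;*
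2. $\mu_V^N(\mathcal C_j)\le e^{-cN^2}$ *for every $j$;*
3. $\|x-x'\|_2\ge c$ *whenever $x\in\mathcal C_j$, $x'\in\mathcal C_{j'}$ and $j\ne j'$.*

There are therefore at least $e^{cN^2}-1$ clusters. The order $N^2$ in the exponent is optimal, since a bounded set contains at most $e^{CN^2}$ points at mutual distance $c$. The clusters are not explained by unitary symmetry, because each is invariant. Nor can finitely many moments tell them apart, since at a fixed resolution these take boundedly many values on a typical set.

Such decompositions are known for systems with quenched disorder [AC08, BJ24, EMS25]. Physicists have long argued, by replica computations and simulations, that deterministic systems can generate their own disorder [BM94, MPR94], and matrix models were proposed as examples in [CKPR95]. To our knowledge, Theorem 1.2 is the first proof of a glass phase in a unitarily invariant matrix model with a fixed potential.

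It also has a dynamical consequence. Let $dY_t=dB^N_t-\frac12\mathcal DV(Y_t)\,dt$ be the Langevin equation, where $\mathcal DV$ is the cyclic gradient and $B^N$ is a Hermitian Brownian motion with GUE law at time $1$.

**Theorem 1.3 (Trapping of the Langevin dynamics).** *Let $V$ and $c$ be as in Theorem 1.2, and let $N$ be large. If $Y_0$ has law $\mu_V^N$, then with probability at least $1-e^{-cN^2/4}$ the process stays within distance $c/2$ of a single cluster up to time $e^{cN^2/4}$. Moreover, on invariant functions, the spectral subspace of minus the generator for $[0,e^{-cN^2/2}]$ has dimension at least $\lfloor e^{cN^2/4}\rfloor$.*

We now describe the construction. Averaging long words over a quantum expander turns a large family of Gaussian matrices, which we call the *seed*, into a random field of $p$-spin type on a product of unitary groups. If the seed were quenched, this field would have exponentially many wells. But the seed is part of the model, which causes two problems. It can drift and carry the wells with it. It can also adapt to the variables that use it and stop being typical.

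We solve both problems by storing the seed in the position of a single variable. The seed is first expanded into a list of long words, which detects very small displacements. These words are fed one at a time into a chain of states of fixed size. At each step, the values of the field at the current state are compressed and written into the next state. The chain is a deterministic function of independent GUE matrices, so it does not change their law. Only the last state is tilted, and this pushes it into a well. Then the last state is trapped if the seed is still, each state is trapped if the seed and the next state are still, and the seed is trapped if all the states are.

Several ideas come from earlier work. Steering a long word by small changes of its letters is the idea behind the isomorphism of the free group factors [OA26a], although we use no result of that paper. Lemmas 2.2 and 3.2 are robust versions of facts about quantum expanders [Has07, Pis14]. The barrier around a well is an overlap gap [Gam21], obtained by planting [AC08]. That small overlaps improve the concentration of a free energy is a familiar principle for spin glasses [Cha14, Sub24].

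The integers $d$ and $k$ are very large, and we have not tried to reduce them. We do not claim that the clusters have small diameter in every coordinate, and we do not settle the large deviation principle.

The sections are arranged as follows.

- §2 fixes notation and collects Gaussian estimates.
- §3 proves two results on words in unitary matrices.
- §4 studies the random field.
- §5 constructs the potential and proves Theorem 1.2.
- §6 proves Theorems 1.1 and 1.3.

## 2. Standard definitions

### 2.1 Notation

Constants never depend on $N$, and $N$ is taken large after all other parameters are fixed. We write $\|x\|_r=(\operatorname{tr}|x|^r)^{1/r}$, and $\|x\|$ for the operator norm. For tuples,

$$\langle x,y\rangle=\sum_i\operatorname{Re}\operatorname{tr}x_i^*y_i,\qquad \|x\|_1=\sum_i\|x_i\|_1,\qquad \|x\|=\max_i\|x_i\| .$$

The Hermitian parts of a matrix $x$ are $\operatorname{Re}x$ and $\operatorname{Im}x$. Functions act on tuples coordinatewise.

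For Hermitian $a$, define the unitary $\mathsf u(a)=(1+i\sqrt2a)(1-i\sqrt2a)^{-1}$. The identity

$$\mathsf u(a)-\mathsf u(a')=2\sqrt2\,i\,(1-i\sqrt2a)^{-1}(a-a')(1-i\sqrt2a')^{-1}$$

gives

$$\|\mathsf u(a)-\mathsf u(a')\|_2\le3\|a-a'\|_2,\tag{2.1}$$

$$\|a-a'\|_2\le2\|\mathsf u(a)-\mathsf u(a')\|_2\quad\text{if }\|a\|,\|a'\|\le1,\tag{2.2}$$

$$\|a-a'\|_1\le C_R\|\mathsf u(a)-\mathsf u(a')\|_2^{1/2}\quad\text{if }\|a\|_2,\|a'\|_2\le R.\tag{2.3}$$

For (2.3), bound $\|a-a'\|_{2/3}$ by Hölder's inequality and use $\|x\|_1^2\le\|x\|_{2/3}\|x\|_2$.

For Hermitian $a$, let $\phi(a)=a(1+a^2)^{-1}=\operatorname{Re}(a+i)^{-1}$. For general $x$, let $\phi(x)=\phi(\operatorname{Re}x)+i\phi(\operatorname{Im}x)$. Then $\|\phi(x)\|\le1$ and $\phi(ix)=i\phi(x)$. By the resolvent identity, $\phi$ is $1$-Lipschitz for $\|\cdot\|_2$ and $2$-Lipschitz for $\|\cdot\|_1$.

The unit ball of a real normed space of dimension $m$ has an $\varepsilon$-net of size $(1+2/\varepsilon)^m$. Any two unitaries are related by $U'=Ue^{ia}$ with $\|a\|_2\le\frac\pi2\|U-U'\|_2$, and $a\mapsto e^{ia}$ is $1$-Lipschitz. Hence a ball of radius $t$ in $U(N)^q$ is covered by $(1+\pi t/\varepsilon)^{qN^2}$ balls of radius $\varepsilon$.

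### 2.2 Random matrix theory

A GUE tuple has law $\gamma$, with density proportional to $e^{-N^2\|x\|_2^2/2}$. A Ginibre matrix is $g+ig'$ with $g,g'$ independent GUE matrices. Its law is invariant under multiplication by unitaries. We use Wigner's theorem, the fact that $\gamma(\|x\|\le3)\to1$, and Gaussian concentration [AGZ10]. The last says that if $F$ is $\lambda$-Lipschitz, then

$$\mathbb Ee^{N^2(F-\mathbb EF)}\le e^{N^2\lambda^2/2},\qquad \mathbb P(F-\mathbb EF\ge t)\le e^{-N^2t^2/2\lambda^2},\qquad \operatorname{Var}F\le\frac{\lambda^2}{N^2}.\tag{2.4}$$

Consequently, for $M$ such functions,

$$\mathbb E\max_j(F_j-\mathbb EF_j)\le\lambda N^{-1}\sqrt{2\log M}.\tag{2.5}$$

**Lemma 2.1.** *For all $\sigma,T>0$ there is $r>0$ such that a GUE matrix $g$ satisfies*

$$\mathbb P\big(\|\mathsf u(b+\sigma g)-y\|_2\le r\big)\le e^{-TN^2}$$

*for every matrix $y$ and every Hermitian $b$ with $\|b\|\le1$.*

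*Proof.* Choose $R$ with $\mathbb P(\|g\|_2>R)\le\frac12e^{-TN^2}$. By (2.3), the rest of the event lies in a $\|\cdot\|_1$-ball of radius $C_{\sigma,R}\sqrt r$. It remains to see that such a ball of radius $t$ has probability at most $(Ct)^{N^2}$.

Let $B_1,B_2,B_\infty$ be the unit balls of Hermitian matrices for $\|\cdot\|_1,\|\cdot\|_2,\|\cdot\|$. The GUE density is at most $e^{N^2/2}/\operatorname{vol}B_2$. Since $\gamma(3B_\infty)\ge\frac12$, we get $\operatorname{vol}B_\infty\ge C^{-N^2}\operatorname{vol}B_2$. The Blaschke–Santaló inequality $\operatorname{vol}B_1\operatorname{vol}B_\infty\le(\operatorname{vol}B_2)^2$ then gives $\operatorname{vol}B_1\le C^{N^2}\operatorname{vol}B_2$, as required. ∎

We call $A\in U(N)^m$ an *$\eta$-expander* if

$$\Big\|\frac1m\sum_{l=1}^mA_l^*xA_l-\operatorname{tr}x\Big\|_2\le\eta\qquad\text{whenever }\|x\|\le1 .$$

In that case every contraction $x$ satisfies

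$$\|x-\operatorname{tr}x\|_2\le\eta+\max_l\|A_lx-xA_l\|_2 .\tag{2.6}$$

**Lemma 2.2.** *Let $\eta,T>0$. For all large $m$, the image under $\mathsf u$ of a GUE $m$-tuple is an $\eta$-expander with probability at least $1-e^{-TN^2}$.*

*Proof.* By unitary invariance, $\mathbb E[\mathsf u(g)^*x\,\mathsf u(g)]=\operatorname{tr}x+\kappa_N(x-\operatorname{tr}x)$, where $1+(N^2-1)\kappa_N=\mathbb E|\operatorname{Tr}\mathsf u(g)|^2$. The semicircle integral of $(1+2t^2)^{-1}$ is $\frac12$, so that of $\mathsf u$ vanishes, and $\kappa_N\to0$.

For a fixed contraction $x$, the norm in the definition has mean at most $|\kappa_N|+m^{-1/2}$, and it is $6m^{-1/2}$-Lipschitz in the GUE tuple. Apply (2.4), and take a union bound over an $\eta/4$-net of the contractions, of size $(C/\eta)^{2N^2}$. ∎

## 3. Words in unitary matrices

### 3.1 Encoding many matrices in a few unitaries

For $J$-tuples of matrices, write $\operatorname{cor}(Z,v)=J^{-1}\langle Z,v\rangle$. The next result compresses $hp$ random matrices into $p$ unitaries, while keeping a correlation that does not depend on $h$.

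**Proposition 3.1.** *Let $\alpha\in(0,1]$ and $h\ge1$. There are an integer $p$, words $w_1,\dots,w_J$ in $p$ letters with $J=hp$, none having a repeated letter, and a map $\operatorname{Enc}$ from $J$-tuples of contractions to $U(N)^p$, with the following properties.*

1. *$\operatorname{Enc}$ is given by a formula independent of $N$, using algebraic operations and exponentials $e^{i\xi}$ of Hermitian matrices. It commutes with unitary conjugation, and is Lipschitz for $\|\cdot\|_1$ and $\|\cdot\|_2$ uniformly in $N$.*
2. *Put $\operatorname{Dec}Y=(w_e(Y))_{e\le J}$. If the $Z_e$ are independent random contractions, $iZ_e$ has the same law as $Z_e$, and $\mathbb E\|Z_e\|_2^2\ge\alpha$, then*

$$\mathbb E\operatorname{cor}(Z,\operatorname{Dec}\operatorname{Enc}Z)\ge\alpha^2/24 .$$

*Proof.* Choose primes $r_1,\dots,r_h$ with $r_{j+1}\ge2r_j$. Index the letters by the set $\prod_j\mathbb F_{r_j}^2$, and let $p$ be its size. A *line of type $j$* is obtained by letting the $j$-th coordinate run over a non-vertical line of $\mathbb F_{r_j}^2$ while fixing the other coordinates.

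Such a line has $r_j$ points, and each point lies on $r_j$ of them, so there are $p$ lines of each type. Distinct lines share at most one point. List the $J$ lines by increasing type. If $e$ has type $j$, then

$$\sum_{e'\text{ after }e,\ e'\cap e\ne\emptyset}|e'|^{-2}\le r_j\sum_{j'\ge j}r_{j'}\cdot r_{j'}^{-2}\le2.\tag{3.1}$$

Let $w_e$ be the product of the letters of $e$ in a fixed order.

Set $t=\alpha/6$. Start with all letters equal to $1$ and process the lines in order. When we reach $e$, write $w=y_1\cdots y_r$ for the current value of $w_e$, and put

$$\xi=t\operatorname{Im}(w^*Z_e),\qquad s_l=y_{l+1}\cdots y_r .$$

Replace each $y_l$ by $y_ls_le^{i\xi/r}s_l^*$. Since $s_l^*y_{l+1}s_{l+1}=1$, the product telescopes and $w$ becomes $we^{i\xi}$. Let $\operatorname{Enc}Z$ be the final tuple of letters. Property 1 is clear.

Just before $e$ is processed, $w$ is independent of $Z_e$. Since $\|\xi\|\le t$,

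$$\operatorname{Re}\operatorname{tr}(Z_e^*we^{i\xi})\ge\operatorname{Re}\operatorname{tr}(Z_e^*w)+t\|\operatorname{Im}(w^*Z_e)\|_2^2-t^2/2 .$$

By invariance under multiplication by $i$, the first term has mean zero and $\mathbb E\|\operatorname{Im}(w^*Z_e)\|_2^2=\frac12\mathbb E\|Z_e\|_2^2$. So the left side has mean at least $\alpha t/2-t^2/2$.

A later line $e'$ meeting $e$ multiplies $w_e$ on the right by $se^{i\xi'/|e'|}s^*$. Here $s$ is a unitary determined by the past. Given the past, $\xi'$ has a symmetric law and norm at most $t$. This step therefore changes $\mathbb E\operatorname{Re}\operatorname{tr}(Z_e^*w_e)$ by at most $t^2/(2|e'|^2)$. By (3.1), the final mean is at least $\alpha t/2-3t^2/2=\alpha^2/24$. ∎

### 3.2 Long words detect small displacements

**Lemma 3.2.** *Let $\delta>0$ and $S,\tilde S\in U(N)^P$, and put $S_0=\tilde S_0=1$. Suppose that a subtuple of $\tilde S$ is a $\delta/16$-expander. Let $\ell\ge(36(P+1)/\delta)^2$. If $\|\omega(S)-\omega(\tilde S)\|_2\le1$ for every word $\omega$ of length $\ell$ in the letters $0,\dots,P$, then some unitary $y$ satisfies*

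$$\max_j\|S_j-y\tilde S_jy^*\|_2\le\delta .$$

*Proof.* Let $\Theta(x)=\frac1{P+1}\sum_{j=0}^PS_jx\tilde S_j^*$ and $x_l=\Theta^l(1)$. Each $x_l$ is a contraction, and $\|x_l\|_2$ is nonincreasing. The hypothesis gives $\operatorname{Re}\operatorname{tr}x_\ell\ge\frac12$. Hence some $x=x_l$ with $l<\ell$ has $t:=\|x\|_2\ge\frac12$ and $\|x\|_2^2-\|\Theta x\|_2^2\le1/\ell$.

Use the identity

$$\|x\|_2^2-\|\Theta x\|_2^2=\frac1{(P+1)^2}\sum_{j<j'}\|S_jx\tilde S_j^*-S_{j'}x\tilde S_{j'}^*\|_2^2 .$$

It shows that $\|S_jx\tilde S_j^*-x\|_2\le\tau:=\delta/36$ for all $j$. Therefore $\|\tilde S_jx^*x\tilde S_j^*-x^*x\|_2\le2\tau$. With $\eta=\delta/16$, (2.6) gives $\|x^*x-t^2\|_2\le2\tau+\eta$, and so $\||x|-t\|_2\le4\tau+2\eta$.

Write $x=y|x|$ with $y$ unitary. Then $t\|S_jy\tilde S_j^*-y\|_2\le9\tau+4\eta=\delta/2$, and the claim follows. ∎

## 4. A Gaussian field on unitary tuples

Let $g$ be a GUE matrix. The quantities $2\mathbb E\operatorname{tr}\phi(g)^2$ and $\mathbb E\operatorname{tr}\phi(g+1)$ have positive limits. For the second, this holds because $\phi$ is odd and positive on $(0,\infty)$, while the semicircle density is even and decreasing on $[0,2]$. Fix $\alpha\in(0,1]$ smaller than both limits, and put

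$$\theta=\alpha^2/200,\qquad\beta=1/(2\theta).$$

We apply Proposition 3.1 with this $\alpha$ and an integer $h\ge4$ chosen below. Set $q=2p+2$, so that $q\le4J/h\le J$. On $U(N)^q$ we use the distance $\Delta(U,U')=q^{-1/2}\|U-U'\|_2$.

### 4.1 The field and its covariance

Let $n$ be a large integer and let $A\in U(N)^m$ be an $n^{-3}$-expander. For $U\in U(N)^q$, consider the $3qm$ unitaries $U_j^\epsilon A_l$, with $j\le q$, $l\le m$ and $\epsilon\in\{-1,0,1\}$. Let $f(U)$ range over their $D=(3qm)^n$ ordered products of length $n$, and put

$$K(U,U')=\frac1D\sum_ff(U)^*f(U').$$

**Lemma 4.1.** *With $\Delta=\Delta(U,U')$, we have*

$$\|K(U,U')\|_2\le e^{-n\Delta^2/4}+n^{-2},\tag{4.1}$$

$$\Big(\frac1D\sum_f\|f(U)-f(U')\|_2^2\Big)^{1/2}\le\min\big(\sqrt n\,\Delta+2/n,\ n\Delta\big).\tag{4.2}$$

*Proof.* We have $K=\Psi^n(1)$, where

$$\Psi(x)=\frac1{3qm}\sum_{j,l,\epsilon}A_l^*U_j^{-\epsilon}x\,U_j'^{\,\epsilon}A_l$$

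is a contraction for $\|\cdot\|_2$. The expander property gives $\|\Psi(1)-z\|_2\le n^{-3}$ with $z=1-\Delta^2/3\in[-\frac13,1]$. By induction, $\|K-z^n\|_2\le n^{-2}$. Since $|z|\le e^{-\Delta^2/4}$, this proves (4.1).

The square of the left side of (4.2) equals $2-2\operatorname{Re}\operatorname{tr}K\le\frac23n\Delta^2+2n^{-2}$. The bound $n\Delta$ follows by changing one factor at a time. ∎

Let $G=(G_{e,f})$, with $e\le J$, be independent Ginibre matrices. Define

$$H_e(U)=D^{-1/2}\sum_fG_{e,f}\,f(U),\qquad Z(U)=\phi(H(U)).$$

The linear map $G\mapsto H(U)$ is a coisometry, and for fixed $U$ the $H_e(U)$ are independent Ginibre matrices.

### 4.2 The margin around a well

Put $\rho=\rho_0/\sqrt n$, with $\rho_0$ chosen below. The *shell* of $U$ is the set of $U'$ with $\rho\le\Delta(U,U')\le3\rho$. For $v\in U(N)^J$, define

$$\operatorname{mar}(U,v)=\operatorname{cor}(Z(U),v)-\max_{U'\text{ in the shell of }U}\operatorname{cor}(Z(U'),v).$$

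With $\mathbf 1=(1,\dots,1)$, we will use three functions of $(G,U)$:

$$\mathsf m=\operatorname{mar}\big(U,\operatorname{Dec}\operatorname{Enc}Z(U)\big),\qquad\mathsf m_*=\operatorname{mar}(U,\mathbf 1),\qquad F_*=\beta J\operatorname{cor}(Z(U),\mathbf 1).$$

Note that $|F_*|\le\beta J$. The number $\Lambda=N^{-2}\log\mathbb Ee^{N^2F_*}$ depends on neither $U$ nor $A$.

**Proposition 4.2.** *We have $\Lambda\ge3J$. There are absolute constants $\rho_0$, $h$ and $s\in(0,1)$ such that, for all large $n$, every $n^{-3}$-expander $A$ and every $U$,*

$$\mathbb P(\mathsf m<2\theta)\le e^{-sN^2},\qquad\mathbb E\big[e^{N^2F_*}1_{\mathsf m_*<2\theta}\big]\le e^{N^2(\Lambda-s)}.$$

*Proof.* Shifting every $H_e(U)$ by the identity costs relative entropy $JN^2/2$. By Jensen's inequality, $\Lambda\ge\beta J\alpha-J/2\ge3J$.

By (2.4), there is an absolute constant $R_0$ such that

$$\mathbb P\big(\|H(U)\|_2>R_0\sqrt J\big)\le e^{-(\beta+1)JN^2}.\tag{4.3}$$

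**Step 1: the shell.** Condition on a value of $H(U)$ with $\|H(U)\|_2\le R_0\sqrt J$. Let $v\in U(N)^J$ be determined by this value. We claim that

$$\mathbb P\Big(\max_{\text{shell}}\operatorname{cor}(Z(U'),v)>2\theta\ \Big|\ H(U)\Big)\le e^{-\theta^2JN^2/2}.\tag{4.4}$$

Let $G^\perp_{e,f}=G_{e,f}-D^{-1/2}H_e(U)f(U)^*$. This is the orthogonal projection of $G$ onto the kernel of $G\mapsto H(U)$, so it is independent of $H(U)$. If $H^\perp$ is the field built from $G^\perp$, then

$$H_e(U')=H_e^\perp(U')+H_e(U)K(U,U').$$

On the shell, (4.1) shows that replacing $H$ by $H^\perp$ changes $\operatorname{cor}(Z(U'),v)$ by at most $2R_0(e^{-\rho_0^2/4}+n^{-2})$. Choose $\rho_0$ so that this is at most $\theta/3$ for large $n$. Below, $C$ depends only on $\rho_0$.

For $j\ge0$, let $\mathcal N_j$ be a $2^{-j}n^{-1/2}$-net, for $\Delta$, of the ball of radius $3\rho$ about $U$. We can arrange $\log|\mathcal N_j|\le Cq(1+j)N^2$. Each function $\operatorname{cor}(\phi(H^\perp(U')),v)$ of $G^\perp$ is odd and $J^{-1/2}$-Lipschitz. By (2.5), its maximum over $\mathcal N_{j_0}$ has mean at most $C\sqrt{(1+j_0)/h}$.

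Next take $U'\in\mathcal N_j$ and $U''\in\mathcal N_{j+1}$ with $\Delta(U',U'')\le2^{1-j}n^{-1/2}$. Put

$$s_j=\min\big(2^{1-j}+2/n,\ 2^{1-j}\sqrt n\big).$$

By (4.2) and the Cauchy–Schwarz inequality, $J^{-1}\|H^\perp(U')-H^\perp(U'')\|_1$ has mean at most $\sqrt2s_j$ and is $s_jJ^{-1/2}$-Lipschitz. By (2.5) and $q\le J$, its maximum over these pairs has mean at most $Cs_j\sqrt{1+j}$.

Since $\phi$ is $2$-Lipschitz for $\|\cdot\|_1$, chaining gives

$$\mathbb E\max_{\text{shell}}\operatorname{cor}(\phi(H^\perp(U')),v)\le C\sqrt{\frac{1+j_0}h}+C\sum_{j\ge j_0}s_j\sqrt{1+j}.$$

The last sum is at most $C2^{-j_0/2}+C(\log n)^{3/2}/n$. Choose $j_0$, and then $h$, so that the right side is at most $2\theta/3$ for large $n$. The maximum in (4.4) now has conditional mean at most $\theta$. It is $J^{-1/2}$-Lipschitz in $G^\perp$, so (4.4) follows from (2.4).

**Step 2: the margin $\mathsf m$.** By Proposition 3.1, $\operatorname{cor}(Z(U),\operatorname{Dec}\operatorname{Enc}Z(U))$ has mean at least $\alpha^2/24\ge8\theta$. It is a Lipschitz function of $H(U)$, with a constant depending only on $h$. So it is at least $4\theta$ except with probability $e^{-s'N^2}$, where $s'>0$ does not depend on $n$. Together with (4.3) and (4.4), this gives the first estimate.

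**Step 3: the margin $\mathsf m_*$.** Work under the probability measure with density $e^{N^2(F_*-\Lambda)}$. If $\operatorname{cor}(Z(U),\mathbf 1)<4\theta$, then $F_*<2J$, so this event has probability at most $e^{-JN^2}$. The event in (4.3) also has probability at most $e^{-JN^2}$. The density depends only on $H(U)$, so (4.4) remains valid. This gives the second estimate. ∎

From now on $\rho_0,h,s$ are fixed, and so are $p,q,J$.

### 4.3 Uniform self-averaging

In our model, the point $U$ will depend on $G$. We therefore need estimates that hold for a fixed $G$ near every possible center.

Write $H^G$ to show the dependence of the field on $G$. Call a continuous function $F(G,U)$ *$L$-local* if $|F|\le L$ and

$$|F(G,U)-F(G',U)|\le L\max_{\Delta(U,U')\le3\rho}\|H^{G-G'}(U')\|_1 .$$

Let $\Lambda_-(F)$ and $\Lambda_+(F)$ be the infimum and supremum over $U$ of $N^{-2}\log\mathbb Ee^{N^2F(G,U)}$.

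**Proposition 4.3.** *Let $\sigma,L,\varepsilon,T>0$. For all large $n$, every $n^{-3}$-expander $A$ and every $L$-local $F$, the following holds with probability at least $1-e^{-TN^2}$ over $G$. For all Hermitian $q$-tuples $b$ with $\|b\|\le1$,*

$$\int_{\|g\|\le4}e^{N^2F(G,\mathsf u(b+\sigma g))}\,d\gamma(g)\ge e^{N^2(\Lambda_-(F)-\varepsilon)},$$

$$\int e^{N^2F(G,\mathsf u(b+\sigma g))}\,d\gamma(g)\le e^{N^2(\Lambda_+(F)+\varepsilon)}.$$

*Proof.* Fix $b$. Let $\Omega$ be either the whole space or $\{\|g\|\le3\}$, so that $\gamma(\Omega)\ge\frac12$. Put

$$\Xi(G)=N^{-2}\log\int_\Omega e^{N^2F(G,\mathsf u(b+\sigma g))}\,d\gamma(g).$$

We show that $\Xi$ has a very small Lipschitz constant.

By locality and duality, $\nabla_GF(G,U)$ lies, wherever it exists, in the closed convex hull of the vectors

$$L\big(D^{-1/2}a_e\,f(U')^*\big)_{e,f},\qquad\|a_e\|\le1,\quad\Delta(U,U')\le3\rho .$$

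The inner product of two such vectors, attached to $U'$ and $U''$, is at most $L^2J\|K(U',U'')\|_2\le L^2J$.

For almost every $G$, the gradient $\nabla\Xi$ is the average of $\nabla_GF$ under the Gibbs measure defined by the integrand. This measure has density at most $2e^{2LN^2}$ with respect to $\gamma$. By Lemma 2.1, there is $r=r(\sigma,L)>0$ such that two independent samples $U^1,U^2$ from it satisfy $\Delta(U^1,U^2)\ge r$, except with probability $2e^{-N^2}$. This holds for every $G$. Once $6\rho\le r/2$, (4.1) gives

$$\|\nabla\Xi\|_2^2\le\lambda^2:=L^2J\big(e^{-nr^2/16}+n^{-2}+2e^{-N^2}\big).$$

Thus $\lambda$ is as small as we wish when $n$ is large.

By Fubini's theorem, $N^{-2}\log\mathbb Ee^{N^2\Xi}$ lies between $\Lambda_-(F)-o(1)$ and $\Lambda_+(F)$. By (2.4) and Jensen's inequality, it is within $\lambda^2/2$ of $\mathbb E\Xi$. So for large $n$,

$$\Lambda_-(F)-\varepsilon/2\le\Xi\le\Lambda_+(F)+\varepsilon/2$$

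except with probability $2e^{-\varepsilon^2N^2/32\lambda^2}$. For any fixed $\varepsilon'>0$ and large $n$, a union bound makes this true, with probability at least $1-e^{-TN^2}$, for both choices of $\Omega$ and all centers in an $\varepsilon'$-net of the unit ball for the operator norm.

Now let $b$ be arbitrary, let $b'$ be a nearest point of the net, and put $z=(b-b')/\sigma$. Substituting $g-z$ for $g$ changes the center to $b'$ and multiplies the integrand by $e^{N^2(\langle g,z\rangle-\|z\|_2^2/2)}$. Choose $R\ge3\sqrt q$ with $\gamma(\|g\|_2>R)\le e^{-(2L+1)N^2}$. Choose $\varepsilon'$, independently of $n$, so small that $\|z\|\le1$, $\|z\|_2\le1$, and this factor lies between $e^{-\varepsilon N^2/4}$ and $e^{\varepsilon N^2/4}$ on $\{\|g\|_2\le R+1\}$.

The translate of $\{\|g\|\le4\}$ contains $\{\|g\|\le3\}$, which gives the lower bound. For the upper bound, the region $\|g\|_2>R$ of the original integral contributes at most $e^{-(L+1)N^2}\le e^{N^2(\Lambda_+(F)-1)}$. ∎

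## 5. Construction of the potential

### 5.1 The model

Let $\chi:\mathbb R\to[0,1]$ be a Lipschitz function equal to $1$ on $(-\infty,\theta]$ and to $0$ on $[2\theta,\infty)$. The three functions

$$F_*,\qquad s\chi(\mathsf m),\qquad F_*+s\chi(\mathsf m_*)\tag{5.1}$$

are $L$-local for a constant $L$ independent of $n$ and $A$, because $\phi$, $\operatorname{Enc}$ and $\operatorname{Dec}$ are Lipschitz for $\|\cdot\|_1$. By Proposition 4.2, their values of $\Lambda_+$ are at most

$$\Lambda,\qquad N^{-2}\log2,\qquad\Lambda+N^{-2}\log2,$$

respectively. Also $\Lambda_-(F_*)=\Lambda$.

Put $\varepsilon=s/10$ and $T=\beta J+2$. Call an event *negligible* if its $\gamma$-probability is at most $e^{-TN^2}$. We choose the remaining parameters in the following order.

1. Choose $R_1$ so that $\|g\|_2>R_1$ is negligible for a GUE $q$-tuple. Then choose $\sigma>0$ with $12\sigma R_1\sqrt p\le\theta/20$.
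2. Choose $n$ so that Propositions 4.2 and 4.3 apply and $6\rho\sqrt{pq}\le\theta/20$.
3. Choose $m$ by Lemma 2.2, so that failing to be an $n^{-3}$-expander is negligible. This fixes $D$. Choose $R_2$ so that $\|G\|_2>R_2$ is negligible.
4. Let $r_1$ be given by Lemma 2.1 with both of its parameters equal to $1$. Choose $\delta\le\min(\rho/8,r_1/3)$ with the following property. If two pairs $(A,G)$ and $(\tilde A,\tilde G)$ satisfy $\|G\|_2,\|\tilde G\|_2\le R_2$, and the corresponding coordinates of $A$, $\mathsf u(\operatorname{Re}G)$ and $\mathsf u(\operatorname{Im}G)$ differ by at most $2\delta$ in $\|\cdot\|_2$, then
$$\|Z_e(U)-\tilde Z_e(U)\|_1\le\theta/10\quad\text{for all }e\text{ and }U.\tag{5.2}$$
This is possible by (2.3) and the inequality
$$\|H_e-\tilde H_e\|_1\le D^{-1/2}\sum_f\big(\|G_{e,f}-\tilde G_{e,f}\|_1+\|G_{e,f}\|_2\|f-\tilde f\|_2\big).\tag{5.3}$$
5. Choose $m'$ by Lemma 2.2, so that failing to be a $\delta/16$-expander is negligible. Require also $m'\ge T+\log(1+6\pi/r_1)$.
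6. Put $P=m+m'+2JD$. Choose $\ell$ as in Lemma 3.2, and list the words of length $\ell$ in the letters $0,\dots,P$ as $\omega_1,\dots,\omega_I$.

The model has $d=P+Iq$ Hermitian variables, denoted collectively by $x$. The first $P$ form the *seed*. They consist of an $m$-tuple $a$, an $m'$-tuple $a'$, and the Hermitian parts of $G$. We put $A=\mathsf u(a)$ and $A'=\mathsf u(a')$, and we let $S\in U(N)^P$ be the image of the whole seed under $\mathsf u$. The other variables form $q$-tuples $g^1,\dots,g^I$.

Starting from $Y^1=(1,\dots,1)\in U(N)^p$, define for $i=1,\dots,I$

$$b^i=\big(\operatorname{Re}Y^i,\ \operatorname{Im}Y^i,\ \operatorname{Re}\omega_i(S),\ \operatorname{Im}\omega_i(S)\big),$$

$$U^i=\mathsf u(b^i+\sigma g^i),\qquad Y^{i+1}=\operatorname{Enc}Z(U^i).$$

The field $Z$ is the one built from $A$ and $G$. Finally, set

$$W(x)=F_*(G,U^I).$$

Then $W$ is invariant and $|W|\le\beta J$. The maps $x\mapsto U^i$ and $W$ are uniformly continuous on every $\|\cdot\|_2$-ball, uniformly in $N$. This follows by induction on $i$ from (2.1), (5.3), and the bound $\|y\|_2^2\le\|y\|\|y\|_1$.

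Put $v^i=\operatorname{Dec}Y^{i+1}$ for $i<I$, and $v^I=\mathbf 1$. Choose $R_3$ so that $\|x\|_2>R_3$ is negligible. Let $\mathcal G$ be the set of $x$ such that

- $A$ is an $n^{-3}$-expander and $A'$ is a $\delta/16$-expander;
- $\|G\|_2\le R_2$, $\|x\|_2\le R_3$, and $\|g^i\|_2\le R_1$ for all $i$;
- $\operatorname{mar}(U^i,v^i)\ge\theta$ for all $i$.

This set is compact and invariant.

### 5.2 The weight of the good set

**Proposition 5.1.** *We have*

$$\int_{\|x\|\le4}e^{N^2W}d\gamma\ge e^{N^2(\Lambda-s/5)},\qquad\int_{\mathcal G^c}e^{N^2W}d\gamma\le e^{N^2(\Lambda-7s/10)}.$$

*Proof.* Call the seed *regular* if $A$ is an $n^{-3}$-expander and the conclusion of Proposition 4.3 holds for the three functions (5.1). An irregular seed has probability at most $4e^{-TN^2}$. The center $b^i$ depends only on the seed and on $g^1,\dots,g^{i-1}$, and $\|b^i\|\le1$. So for a regular seed we may apply Proposition 4.3 to the integral over $g^i$.

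With probability tending to one, the seed is regular and all variables other than $g^I$ have operator norm at most $4$. Integrating over $g^I$ gives the first inequality.

For the second, a negligible event contributes at most $e^{(\beta J-T)N^2}\le e^{N^2(\Lambda-s)}$. This accounts for irregular seeds and for the first two conditions defining $\mathcal G$.

Now fix a regular seed. For $i<I$, the margin $\operatorname{mar}(U^i,v^i)$ equals $\mathsf m(G,U^i)$. Using the function $s\chi(\mathsf m)$, we see that it is less than $\theta$ with conditional probability at most $2e^{N^2(\varepsilon-s)}$. This event does not involve $g^I$, and the integral of $e^{N^2W}$ over $g^I$ is at most $e^{N^2(\Lambda+\varepsilon)}$. So the event contributes at most $2e^{N^2(\Lambda+2\varepsilon-s)}$.

For $i=I$, the function $F_*+s\chi(\mathsf m_*)$ bounds the contribution by $2e^{N^2(\Lambda+\varepsilon-s)}$. The number of events does not depend on $N$, so we may sum these bounds. ∎

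### 5.3 The clusters

Fix $\tilde x\in\mathcal G$, and mark the quantities attached to it with a tilde. Let $\mathcal U(\tilde x)$ be the set of points of $\mathcal G$ having a unitary conjugate that satisfies

$$\max_j\|S_j-\tilde S_j\|_2\le\delta,\qquad\max_i\Delta(U^i,\tilde U^i)\le2\rho .\tag{5.4}$$

**Proposition 5.2.** *The set $\mathcal U(\tilde x)$ is negligible. Moreover, there is $c_0>0$, independent of $\tilde x$, such that every $x\in\mathcal G$ at distance less than $c_0$ from $\mathcal U(\tilde x)$ belongs to $\mathcal U(\tilde x)$.*

*Proof.* Take an $r_1/3$-net of $U(N)$ of size $(1+6\pi/r_1)^{N^2}$. On $\mathcal U(\tilde x)$, some $y$ in the net satisfies $\|A'_l-y\tilde A'_ly^*\|_2\le r_1$ for all $l\le m'$. For fixed $y$ this has probability at most $e^{-m'N^2}$. The first claim follows from the choice of $m'$.

For the second claim, choose $c_0$ by uniform continuity so that, after conjugating $x$,

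$$\max_j\|S_j-\tilde S_j\|_2\le2\delta,\qquad\max_i\Delta(U^i,\tilde U^i)\le3\rho .$$

We improve these bounds to (5.4).

**Step 1: the centers are close.** By (2.1), $\|U^i-\mathsf u(b^i)\|_2\le3\sigma R_1$, and the same holds for $\tilde x$. So (2.2) gives

$$\|b^i-\tilde b^i\|_2\le6\rho\sqrt q+12\sigma R_1\le\frac\theta{10\sqrt p}.$$

This bounds both $\|\omega_i(S)-\omega_i(\tilde S)\|_2$ and $\|Y^i-\tilde Y^i\|_2$. The words $w_e$ have no repeated letter, so $\|v^i_e-\tilde v^i_e\|_2\le\theta/10$ for all $i$ and $e$. Together with (5.2), this gives

$$\big|\operatorname{cor}(Z(U),v^i)-\operatorname{cor}(\tilde Z(U),\tilde v^i)\big|\le\theta/5\quad\text{for all }U\text{ and }i.\tag{5.5}$$

**Step 2: no state is on its shell.** Suppose that $\Delta(U^i,\tilde U^i)\ge\rho$. Then each of these two points lies in the shell of the other. Since $x,\tilde x\in\mathcal G$,

$$\operatorname{cor}(Z(U^i),v^i)-\operatorname{cor}(Z(\tilde U^i),v^i)\ge\theta,$$

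$$\operatorname{cor}(\tilde Z(\tilde U^i),\tilde v^i)-\operatorname{cor}(\tilde Z(U^i),\tilde v^i)\ge\theta .$$

Adding these and using (5.5) gives $2\theta\le2\theta/5$, a contradiction. Hence $\Delta(U^i,\tilde U^i)<\rho$ for every $i$.

**Step 3: the seed has not moved.** By Step 1 and Lemma 3.2, there is a unitary $y$ with $\|S_j-y\tilde S_jy^*\|_2\le\delta$ for all $j$. Then $\|y\tilde S_j-\tilde S_jy\|_2\le3\delta$. Applying (2.6) to $\tilde A'$ gives $\|y-\operatorname{tr}y\|_2\le4\delta$.

Conjugation by $y$ therefore moves every unitary by at most $8\delta\le\rho$. By Step 2, the tuple $y^*xy$ satisfies (5.4). ∎

Define the *clusters* $\mathcal C_j$ as the classes of the equivalence relation on $\mathcal G$ generated by unitary conjugacy and by $\|x-x'\|_2<c_0$. They are invariant and lie at mutual distance at least $c_0$. Since $\mathcal G$ is compact, they are compact and finite in number. By Proposition 5.2, each is contained in some $\mathcal U(\tilde x)$, so

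$$\int_{\mathcal C_j}e^{N^2W}d\gamma\le e^{(\beta J-T)N^2}\le e^{N^2(\Lambda-s)}.\tag{5.6}$$

### 5.4 Passing to a polynomial

**Lemma 5.3.** *For every $\tau>0$ there are $k$ and a nonempty open set $\mathcal O$ of self-adjoint polynomials of degree at most $2k$, all confining, such that for $V\in\mathcal O$ and all $N$,*

$$\operatorname{tr}V(x)\ge\tfrac12\|x\|_2^2-W(x)-3\tau\quad\text{for all }x,$$

$$\operatorname{tr}V(x)\le\tfrac12\|x\|_2^2-W(x)+4\tau\quad\text{if }\|x\|\le4 .$$

*Proof.* The function $W$ is the trace of a self-adjoint expression that does not depend on $N$. This expression is built from the coordinates by algebraic operations and continuous functional calculus. By the Weierstrass theorem, there is a self-adjoint polynomial $\Pi$ with $|W-\operatorname{tr}\Pi|\le\tau$ on $\{\|x\|\le8\}$ for all $N$.

Let $r=\max(2,\deg\Pi)$ and $Q(x)=\sum_i\operatorname{tr}(x_i/8)^{2k}$. We claim that, for large $k$,

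$$|W-\operatorname{tr}\Pi|\le2\tau+Q/4\quad\text{everywhere}.\tag{5.7}$$

By Hölder's inequality and $t^r\le2^r+2^{r-2k}t^{2k}$, we have $|W|+|\operatorname{tr}\Pi|\le C+Q/8$ for large $k$, with $C$ independent of $k$. This proves (5.7) where $Q\ge8C$.

Where $Q\le8C$, let $\bar x$ be obtained by truncating all eigenvalues to $[-8,8]$. Then

$$\|x_i-\bar x_i\|_r^r\le8C\sup_{t\ge8}(t-8)^r(8/t)^{2k},$$

which tends to $0$ as $k\to\infty$. By Hölder's inequality and the uniform continuity of $W$, replacing $x$ by $\bar x$ changes $W-\operatorname{tr}\Pi$ by at most $\tau$ for large $k$. This proves (5.7).

Let $\mathcal O$ consist of the polynomials

$$V=\tfrac12\sum_iX_i^2-\Pi+\sum_i(X_i/8)^{2k}+\Pi',$$

where $\Pi'$ is self-adjoint, has degree at most $2k$, and has coefficients small enough that $|\operatorname{tr}\Pi'|\le\tau+Q/4$. Then

$$\big|\operatorname{tr}V-\tfrac12\|x\|_2^2+W-Q\big|\le3\tau+Q/2 .$$

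This gives confinement and the lower bound. The upper bound follows because $Q\le d\,4^{-k}$ on $\{\|x\|\le4\}$. ∎

*Proof of Theorem 1.2.* Apply Lemma 5.3 with $\tau=s/28$. For $V\in\mathcal O$ and every Borel set $E$,

$$\mu_V^N(E)\le e^{sN^2/4}\,\frac{\int_Ee^{N^2W}d\gamma}{\int_{\|x\|\le4}e^{N^2W}d\gamma}.$$

By Proposition 5.1 and (5.6), the set $\mathcal G^c$ and each cluster have probability at most $e^{-sN^2/4}$. The theorem follows with $c=\min(c_0,s/4)$. ∎

## 6. Proofs of corollaries

Fix $V\in\mathcal O$, let $c<1$ be the constant of Theorem 1.2, and write $\mu=\mu_V^N$. The Langevin process is reversible for $\mu$, with Dirichlet form

$$\mathcal E(\psi)=\frac1{2N^2}\int\|\nabla\psi\|_2^2\,d\mu .$$

For a union $E$ of clusters, put $\psi_E=(1-\frac2c\operatorname{dist}(\cdot,E))_+$. This function is invariant. It equals $1$ on $E$ and $0$ on the other clusters, and its gradient vanishes almost everywhere on $\mathcal G$. Hence, for large $N$,

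$$\mathcal E(\psi_E)\le\frac2{c^2N^2}\,\mu(\mathcal G^c)\le e^{-cN^2}.\tag{6.1}$$

### 6.1 Proof of the non-existence of transport (Theorem 1.1)

For part 2, choose $E$ so that both $E$ and $\mathcal G\setminus E$ have probability at least $\frac13$. Then $\operatorname{Var}_\mu\psi_E\ge\frac19$. If $\mu$ is an $L$-Lipschitz image of $\gamma$, the Gaussian Poincaré inequality gives $\operatorname{Var}_\mu\psi_E\le2L^2\mathcal E(\psi_E)$. By (6.1), $L\ge e^{cN^2/4}$ for large $N$.

For part 1, let $\nu$ be one component of the mixture, and put $\varepsilon_N=2L_N/(cN)$, which tends to $0$. Apply the variance bound in (2.4) to a truncated distance function. It shows that two sets at distance at least $c/2$ cannot both have $\nu$-measure greater than $\varepsilon_N$.

The $c/4$-neighborhoods of the clusters are at mutual distance at least $c/2$. List them in any order, and consider the first one at which the cumulative $\nu$-measure exceeds $\varepsilon_N$, if there is one. Those before it have total measure at most $\varepsilon_N$, and so do those after it. Thus, after discarding at most one cluster, the neighborhoods of the others have total $\nu$-measure at most $2\varepsilon_N$.

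Do this for each of at most $e^{cN^2/2}$ components, and let $E$ be the union of the remaining clusters. Then $\mu(E)\to1$, while the $c/4$-neighborhood of $E$ has $\nu^N$-measure at most $2\varepsilon_N$. Testing with $\min(\operatorname{dist}(\cdot,E),c/4)$ gives $\liminf d_{\rm BL}(\nu^N,\mu)\ge c/4$. Both parts therefore hold with $c/4$ in place of $c$. ∎

### 6.2 Proof of the trapping of the Langevin dynamics (Theorem 1.3)

We use the Lyons–Zheng decomposition [FOT11, §5.7]. For the stationary process and a compactly supported Lipschitz function $\psi$, it gives

$$\psi(Y_t)-\psi(Y_0)=\tfrac12M_t-\tfrac12(\bar M_{t_0}-\bar M_{t_0-t}),\qquad0\le t\le t_0,$$

where $M$ and $\bar M$ are forward and backward martingales with second moment $2t_0\mathcal E(\psi)$ at time $t_0$. By Doob's inequality,

$$\mathbb E\sup_{t\le t_0}|\psi(Y_t)-\psi(Y_0)|^2\le18\,t_0\,\mathcal E(\psi).$$

Take $\psi=\psi_{\mathcal G}$ and $t_0=e^{cN^2/4}$. By (6.1), except with probability $e^{-cN^2}+18e^{-3cN^2/4}$, we have $\psi(Y_t)>0$ for all $t\le t_0$. The open $c/2$-neighborhoods of the clusters are disjoint and the path is continuous, so it stays in one of them.

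For the spectral statement, group the clusters into $M_N=\lfloor e^{cN^2/4}\rfloor$ disjoint unions $E_l$, each of probability at least $1/(3M_N)$. This is possible by parts 1 and 2 of Theorem 1.2. The functions $\psi_{E_l}$ are nonzero on disjoint open sets, so they are orthogonal both in $L^2(\mu)$ and for $\mathcal E$. By (6.1), the Rayleigh quotient on their span is at most $3M_Ne^{-cN^2}\le e^{-cN^2/2}$. The min–max principle finishes the proof. ∎
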